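\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathsf M}
\newcommand{\Dsp}{D^{s,p}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[The critical fractional $p$-Laplace equation]{Symmetry and classification of positive solutions of the critical fractional $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the positive finite-energy solutions of the critical fractional $p$-Laplace equation in $\R^N$ for $1<p<2$, $0<s<1$ and $sp<N$. They are the translates and dilates of a single function. No minimality property or bound on the Morse index is assumed. For $p>2$, we show that every such solution is radial and strictly decreasing about some point, provided that $s>\frac12-\frac1p$. In particular, symmetry holds for every $p$ when $s\ge\frac12$. Both proofs split the singular kernel into a regularized kernel, which supplies a strict inequality, and a remainder that is still monotone. For uniqueness, we combine this splitting with an oscillation theorem for the linear equation satisfied by the difference of two solutions.
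\end{abstract}
\maketitle

\section{Introduction}\label{s1}
\subsection{Background and main ideas}
Let $N\ge1$, $0<s<1$ and $1<p<N/s$, and let $q:=Np/(N-sp)$. The Euler--Lagrange equation of the fractional Sobolev inequality is
\begin{equation}\label{1-1}
(-\Delta_p)^su(x):=\mathrm{p.v.}\!\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{N+sp}}\dd y=u(x)^{q-1}.
\end{equation}
It is invariant under translations and under the dilations $u_\lambda(x):=\lambda^{N/q}u(\lambda x)$. The classification problem asks whether these invariances produce all positive solutions from one of them. The question arises because entire solutions appear as profiles of noncompact Palais--Smale sequences~\cite{BSY}, and nothing forces such a profile to be a minimizer.

The answer is known when the operator is linear or local. For the Laplacian it is due to Gidas, Ni and Nirenberg~\cite{GNN} and Caffarelli, Gidas and Spruck~\cite{CGS}, and for the fractional Laplacian to Chen, Li and Ou~\cite{CLO} and Li~\cite{Li}. Finite-energy solutions for the $p$-Laplacian were classified by Damascelli, Merch\'an, Montoro and Sciunzi~\cite{DMMS} and V\'etois~\cite{V} for $p<2$, and by Sciunzi~\cite{S} for $p>2$. In these last works the task is to prove radial symmetry, after which an ordinary differential equation gives uniqueness.

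When $s<1$ and $p\ne2$, there is no Kelvin transform and no ordinary differential equation, so symmetry and uniqueness are separate problems. Brasco, Mosconi and Squassina~\cite{BMS} studied the extremals of the Sobolev inequality, which are radial by rearrangement, and found their rate of decay. Chen and Li~\cite{CL} developed a moving plane method for $C^{1,1}_{\mathrm{loc}}$ solutions. Xu and Yang~\cite{XY} recently extended it to weak solutions in the singular range of $p$, and proved symmetry and decay for finite-energy solutions of~\eqref{1-1} in that range. Comparison principles and symmetry results for Dirichlet problems appear in~\cite{BRS,YZ}. These works leave open the uniqueness of positive solutions of~\eqref{1-1} for $p\neq2$ and, as far as we know, their symmetry for $p>2$.

We solve the classification problem in the energy space for all $1<p<2$. For $p>2$ we prove symmetry under the condition $s>\frac12-\frac1p$.

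Our starting point is an idea of Hajaiej, Li and Zhan~\cite{HLZ}, who trace it to De Luca, Novaga and Ponsiglione~\cite{DNP}. To find the equality cases of a logarithmic P\'olya--Szeg\H{o} inequality, they express the energy through the supermodular function $a^p+b^p-|a-b|^p$ and regularize the kernel. Since the difference of two regularized kernels is again radially decreasing, the full deficit dominates the deficit at one fixed scale, where strictness can be read off.

An arbitrary solution need not give equality in a rearrangement inequality. We therefore apply this idea along a continuous Steiner symmetrization $u^t$, following Brock~\cite{Br1,Br2}. Such flows were used for interaction energies by Carrillo, Hittmeir, Volzone and Yao~\cite{CHVY}, and for Gagliardo seminorms, also with regularized kernels, by Delgadino and Vaughan~\cite{DV}. We extract from the fixed scale a quadratic kernel, whose deficit decays exponentially along the flow. The energy of a nonsymmetric function thus drops by at least $ct$. The equation, on the other hand, allows only a drop of size $o(t)$.

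For uniqueness, let $u$ and $v$ be two radial solutions. Unless it vanishes, $u_\lambda-v$ is an eigenfunction of a linear nonlocal operator whose kernel depends on $u_\lambda$ and $v$. Splitting off a regularized kernel a second time, we prove that $u'$ and $v'$ stay away from zero on annuli, which makes the spectrum continuous in $\lambda$. We then show that the second eigenvalue is always simple and that its eigenfunction changes sign at most twice. It follows that $u_\lambda-v$ is a second eigenfunction for every $\lambda$, because this is true for large $\lambda$. A contradiction arises when $u_\lambda^{q-1}$ and $v^{q-1}$ have the same integral. The spectral information thus comes from the limit $\lambda\to\infty$, and not from a variational property of $u$ or $v$.

The use of oscillation bounds in nonlocal uniqueness proofs goes back to Frank and Lenzmann~\cite{FL} and Frank, Lenzmann and Silvestre~\cite{FLS}; see also Fall and Weth~\cite{FW}. The harmonic extension used for the fractional Laplacian is not available for our kernels. In its place we use a four-point inequality, which is a multiplicative form of Kalmanson's condition~\cite{Ka}.

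\subsection{Main results}
We write $\Phi(t):=|t|^{p-2}t$ and $\delta u:=u(x)-u(y)$, and put
$$
K(z):=|z|^{-N-sp},\qquad K_\varepsilon(z):=(|z|^2+\varepsilon^2)^{-(N+sp)/2},\qquad \dd\mu:=\tfrac12K(x-y)\dd x\dd y.
$$
The energy and the energy space are
$$
\E(u):=\iint|\delta u|^p\dd\mu,\qquad \Dsp:=\{u\in L^q(\R^N):\E(u)<\infty\}.
$$
Let $S>0$ be the best constant in the Sobolev inequality
\begin{equation}\label{1-2}
S\norm{u}_q^p\le\E(u),\qquad u\in\Dsp.
\end{equation}
By a \emph{positive solution} we always mean a function $u\in\Dsp$ such that $u>0$ a.e.\ and
\begin{equation}\label{1-3}
\iint\Phi(\delta u)\,\delta\varphi\dd\mu=\int u^{q-1}\varphi\dd x\qquad\text{for all }\varphi\in\Dsp.
\end{equation}
The first result concerns symmetry.

\begin{theorem}\label{thm1-1}
Let $N\ge1$, $0<s<1$ and $1<p<N/s$, and assume that
\begin{equation}\label{1-4}
s>\frac12-\frac1p.
\end{equation}
Then every positive solution of~\eqref{1-1} is radial and strictly decreasing about some point of $\R^N$.
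\end{theorem}

Condition~\eqref{1-4} holds automatically if $p\le2$ or $s\ge\frac12$. The new part of Theorem~\ref{thm1-1} is the degenerate range $p>2$. Our proof also covers the singular range treated in~\cite{XY}, where we go on to classify the solutions.

\begin{theorem}\label{thm1-2}
Let $N\ge1$, $0<s<1$, $1<p<2$ and $sp<N$. If $u$ and $v$ are positive solutions of~\eqref{1-1}, then there are $\lambda>0$ and $x_0\in\R^N$ such that
$$
v(x)=\lambda^{N/q}u(\lambda(x-x_0)).
$$
\end{theorem}

The constant in~\eqref{1-2} is attained by a positive function~\cite{BMS}, a multiple of which solves~\eqref{1-1}. Hence, for $1<p<2$, \emph{every} positive solution is an extremal of the Sobolev inequality and has energy $S^{N/(sp)}$. In particular, there are no positive solutions above the least energy level.

Section~\ref{s2} collects estimates for solutions and for the kernel. The symmetrization inequality is derived in Section~\ref{s3} and applied to Theorem~\ref{thm1-1} in Section~\ref{s4}. Sections~\ref{s5} and~\ref{s6} study the linear equation for a difference of solutions, and Section~\ref{s7} contains the proof of Theorem~\ref{thm1-2}. Section~\ref{s8} explains where the restrictions on $s$ and $p$ enter. A lemma on matrices is deferred to Appendix~\ref{appA}.

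\section{A priori estimates}\label{s2}
The letters $c,C$ stand for positive constants, which may depend on the solutions under consideration unless we say otherwise.

We use some standard facts about $\Dsp$; see~\cite{DPV}. By truncation, \eqref{1-2} holds whenever $|\{|u|>t\}|<\infty$ for all $t>0$. A bounded sequence in $\Dsp$ has a subsequence that converges a.e.\ and weakly in $L^q$. With $\Delta_zw:=w(\cdot+z)-w$, one has
\begin{equation}\label{2-1}
\norm{\Delta_zw}_p^p\le C|z|^{sp}\E(w).
\end{equation}
If $p<2$ and $\omega=\omega(x,y)\ge0$, H\"older's inequality gives
\begin{equation}\label{2-2}
\E(w)\le\Bigl(\iint\omega^{p-2}|\delta w|^2\dd\mu\Bigr)^{p/2}\Bigl(\iint\omega^p\dd\mu\Bigr)^{1-p/2}.
\end{equation}
Here and below, such weighted integrands are taken to be zero where $\delta w=0$.

\begin{lemma}\label{lem2-1}
A positive solution $u$ is bounded and continuous, tends to zero at infinity, and satisfies $u^{q-1}\in L^1(\R^N)$.
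\end{lemma}
\begin{proof}
Let $Y(k):=\int(u-k)^+$. Testing~\eqref{1-3} with $(u-k)^+$ gives
$$
S\norm{(u-k)^+}_q^p\le C\norm{(u-k)^+}_q^q+Ck^{q-1}Y(k).
$$
For large $k$ the first term on the right can be absorbed. Since $Y'(k)=-|\{u>k\}|$ a.e., H\"older's inequality gives $Y^{p-1}\le Ck^{q-1}(-Y')^{p(q-1)/q}$. If $u$ is unbounded, this means that $-(Y^\kappa)'\ge ck^{-q/p}$ for large $k$, with $\kappa=\frac{q-p}{p(q-1)}$. Integrating over $(k,\infty)$, we get $k^{q-1}Y(k)\ge c$. This contradicts $k^{q-1}Y(k)\le\int_{\{u>k\}}u^q\to0$.

A bounded weak solution of $(-\Delta_p)^su=f$ with $f\in L^\infty(\R^N)$ is H\"older continuous on every unit ball, with a bound independent of the ball~\cite{Co}. As $u\in L^q$, it follows that $u\to0$ at infinity.

Now let $I(t):=\int_{\{u>t\}}u^{q-1}$. By dominated convergence, $tI(t)\to0$ as $t\to0$. Testing with $\min\{u,t\}$ and absorbing as before, we find $\norm{\min\{u,t\}}_q^p\le CtI(t)$ for small $t$. Hence
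$$
I(t)-I(2t)\le(2t)^{q-1}|\{u>t\}|\le CI(t)\bigl(tI(t)\bigr)^{q/p-1}.
$$
In particular $I(t)\le\frac32I(2t)$ for small $t$, so $2^{-n}I(2^{-n})$ decays geometrically. Inserting this in the same inequality shows that $I(2^{-n})$ is bounded.
\end{proof}

For $p<2$ we need weighted Sobolev inequalities. Estimates of this type were used for the $p$-Laplacian by Figalli and Zhang~\cite{FZ}. The versions below follow from Picone's identity and require no decay estimates.

\begin{lemma}\label{lem2-2}
Let $1<p<2$, let $u$ be a positive solution, and let $w\in\Dsp$. Then
\begin{equation}\label{2-3}
\int u^{q-2}w^2\dd x\le\iint|\delta u|^{p-2}|\delta w|^2\dd\mu.
\end{equation}
If $0\le w\le u$, then
\begin{equation}\label{2-4}
\norm{u^{p-2}w^2}_{q/p}\le C\iint(|\delta u|+|\delta w|)^{p-2}|\delta w|^2\dd\mu.
\end{equation}
If $u,v$ are positive solutions that are radially nonincreasing about the origin, and $h:=u+v$, then for every $w\in\Dsp$,
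\begin{equation}\label{2-5}
\norm{h^{p-2}w^2}_{q/p}\le C\iint|\delta h|^{p-2}|\delta w|^2\dd\mu.
\end{equation}
The constants depend only on $N,s,p$.
\end{lemma}
\begin{proof}
Consider any functions $h>0$ and $w\ge0$, and let $g:=h(w/h)^{2/p}$, so that $\norm{g}_q^p=\norm{h^{p-2}w^2}_{q/p}$. Suppose that $a:=h(x)>b:=h(y)$. Put $d:=a-b$, $\xi:=w(x)/a$, $\zeta:=w(y)/b$ and $T:=\sqrt{ab}\,|\xi-\zeta|/d$. Picone's identity reads
\begin{equation}\label{2-6}
d\,\delta(w^2/h)=|\delta w|^2-d^2T^2.
\end{equation}
We have $b|\xi-\zeta|\le dT$, and also $b|\xi-\zeta|^{2/p}\le dT^{2/p}$, because $b^{1-1/p}d^{2/p-1}\le a^{1/p}$. From $\delta w=d\xi+b(\xi-\zeta)$ we get $\xi\le|\delta w|/d+T$. Therefore
$$
|\delta g|\le d\xi^{2/p}+Cb\bigl(\xi^{2/p-1}|\xi-\zeta|+|\xi-\zeta|^{2/p}\bigr)\le Cd\Bigl(\frac{|\delta w|}d+T\Bigr)^{2/p}.
$$
Raising this to the power $p$ and using~\eqref{2-6}, we obtain
\begin{equation}\label{2-7}
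c|\delta g|^p+\Phi(\delta h)\,\delta(w^2/h)\le2|\delta h|^{p-2}|\delta w|^2,\qquad c=c(p)>0.
\end{equation}
By symmetry,~\eqref{2-7} holds for all $x,y$.

To prove~\eqref{2-4}, take $h=u$ and use~\eqref{2-7} where $|\delta w|\le|\delta u|$. Elsewhere the left-hand side of~\eqref{2-7} is at most $C|\delta w|^p$, since $g$ and $w^2/u$ are Lipschitz functions of $(u,w)$ on the cone $0\le w\le u$. Now integrate. The second term has a nonnegative integral by~\eqref{1-3}, and~\eqref{1-2} applies to $g$.

For~\eqref{2-3} and~\eqref{2-5} we may replace $w$ by $\min\{|w|,n\}$ and let $n\to\infty$ at the end. Then $w^2/(u+\varepsilon)$ and $w^2/(h+\varepsilon)$ belong to $\Dsp$. Testing~\eqref{1-3} with the first function and using~\eqref{2-6} gives~\eqref{2-3} as $\varepsilon\to0$. For~\eqref{2-5}, write~\eqref{2-7} for $h+\varepsilon$ and multiply it by $(\Phi(\delta u)+\Phi(\delta v))/\Phi(\delta h)$. This factor lies in $[1,2]$, because $\delta u\,\delta v\ge0$. We conclude as before, using the equations for both $u$ and $v$.
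\end{proof}

The next proposition provides the regularity needed in the symmetrization argument.

\begin{proposition}\label{prop2-3}
Let $u$ be a positive solution.
\begin{enumerate}
\item[(i)] If $1<p<2$, then $u>0$ everywhere and $\log u$ is Lipschitz on $\R^N$.
\item[(ii)] If $p\ge2$ and~\eqref{1-4} holds, then $u^{q-2}\in L^{p/(p-2)}$, and there is $\theta>\frac12$ such that $\norm{\Delta_zu}_p\le C|z|^\theta$ for all $z$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $v:=u(\cdot+z)$ and $\eta:=1-v/u\le1$. For $0\le k<1$, test the equations satisfied by $(1-k)u$ and $v$ with $w:=((1-k)u-v)^+=u(\eta-k)^+$, and subtract. If $e$ lies between $0$ and $d$, then
$$
\bigl(\Phi(a)-\Phi(a-d)\bigr)e\ge c(|a|+|e|)^{p-2}e^2.
$$
Moreover, $(1-k)^{p-1}u^{q-1}-v^{q-1}\le Cu^{q-1}\eta$ where $w>0$. Thus~\eqref{2-4} gives
$$
\Bigl(\int\bigl((\eta-k)^+\bigr)^{2q/p}u^q\dd x\Bigr)^{p/q}\le C\int\eta(\eta-k)^+u^q\dd x,
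$$
and this is trivially true for $k\ge1$ as well. Let $M>0$, $k_n:=M(1-2^{-n})$ and $Y_n:=M^{-2}\int((\eta-k_n)^+)^2u^q$. The inequalities of H\"older and Chebyshev yield $Y_{n+1}\le C8^nY_n^{2-p/q}$. Hence $Y_n\to0$ if $Y_0$ is below a fixed constant, and so
\begin{equation}\label{2-8}
\epsilon(z):=\norm{\eta^+}_\infty\le C\Bigl(\int(\eta^+)^2u^q\dd x\Bigr)^{1/2}.
\end{equation}
In particular, $\epsilon(z)\to0$ as $z\to0$.

It suffices to show that $\epsilon(z)\le C|z|$ for small $z$. Otherwise there are $z_n\to0$ such that $\epsilon_n:=\epsilon(z_n)\ge\epsilon(-z_n)$ and $|z_n|/\epsilon_n\to0$. The corresponding functions satisfy $|\eta_n|\le2\epsilon_n$ for large $n$. Testing the equations for $u$ and $v_n$ with $u-v_n$, we get
$$
\iint(|\delta u|+|\delta v_n|)^{p-2}|\delta(u-v_n)|^2\dd\mu\le C\epsilon_n^2.
$$
By~\eqref{2-2}, $(u-v_n)/\epsilon_n$ is bounded in $\Dsp$. It tends to zero in distributions, hence a.e.\ along a subsequence. Thus $\eta_n/\epsilon_n\to0$ boundedly and a.e., contrary to~\eqref{2-8}.

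(ii) The first assertion holds because $u\in L^q\cap L^\infty$ and $(q-2)p\ge q(p-2)$. Testing the equations for $u$ and $u(\cdot+z)$ with $\Delta_zu$, we find
$$
\E(\Delta_zu)\le C\int\bigl(u+u(\cdot+z)\bigr)^{q-2}|\Delta_zu|^2\dd x\le C\norm{\Delta_zu}_p^2.
$$
We iterate with second differences, as in~\cite{BL}. By~\eqref{2-1}, the bound $\norm{\Delta_zu}_p\le C|z|^\theta$ holds with $\theta=s$. Suppose that it holds with some $\theta\le\frac12$. Then~\eqref{2-1}, applied to $\Delta_zu$, gives
$$
\norm{\Delta_z^2u}_p\le C\min\{|z|^\theta,|z|^{s+2\theta/p}\}\le C|z|^{\theta'},\qquad\theta':=\min\{\tfrac34,\,s+2\theta/p\}.
$$
Iterating the identity $2\Delta_z=\Delta_{2z}-\Delta_z^2$, we deduce that $\norm{\Delta_zu}_p\le C|z|^{\theta'}$. Since $\theta'-\theta\ge\min\{\frac14,s-\frac12+\frac1p\}>0$, finitely many steps suffice.
\end{proof}

From now on, radial functions are identified with their profiles. Let $\K(r,\rho)$ and $\K_1(r,\rho)$ be the means of $K(x-y)$ and $K_1(x-y)$ over $|x|=r$, $|y|=\rho$. For $r,\rho$ in a compact subset of $(0,\infty)$, one has $\K(r,\rho)\asymp|r-\rho|^{-1-sp}$. We call a symmetric kernel $J(r,\rho)\ge0$ \emph{monotone} if, in the region $r<\rho$, it is nondecreasing in $r$ and nonincreasing in $\rho$.

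\begin{lemma}\label{lem2-4}
The kernel $\K-\K_1$ is monotone. For $0<r<\rho$ and $d:=\rho-r$,
$$
0<\partial_r\log\K\le\frac Cd,\qquad0<-\partial_\rho\log\K\le\frac Cd,\qquad0\le-\partial_r\partial_\rho\log\K\le\frac C{d^2}.
$$
\end{lemma}
\begin{proof}
With $a:=(N+sp)/2$, we have $\Delta K_1\le2a(sp+2)(|z|^2+1)^{-a-1}\le\Delta K$ for $z\ne0$. Thus $K-K_1$ is positive and subharmonic away from the origin, and it vanishes at infinity. Its mean over a sphere is a radial subharmonic function inside and outside that sphere. The first assertion follows from the maximum principle.

For $r<\rho$ we have the classical expansion
$$
\K(r,\rho)=\rho^{-N-sp}F(r^2/\rho^2),\qquad F:={}_2F_1\bigl(a,1+\tfrac{sp}2;\tfrac N2;\cdot\bigr).
$$
The power series $F$ has positive coefficients, so $t\mapsto\log F(e^{2t})$ is increasing and convex for $t<0$. This gives the three signs. The upper bounds follow from $|D^mK(x-y)|\le Cd^{-m}K(x-y)$ for $m=1,2$.
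\end{proof}

\section{A regularized symmetrization inequality}\label{s3}
For bounded measurable $E,F\subset\R$, define the quadratic deficit
$$
\D(E,F):=\iint_{E\times F}(x-y)^2\dd x\dd y-\frac1{12}|E||F|\bigl(|E|^2+|F|^2\bigr).
$$
If both sets have positive measure and barycenters $b_E,b_F$, then
\begin{align*}
\D(E,F)={}&|E||F|(b_E-b_F)^2+|F|\Bigl(\int_E(x-b_E)^2\dd x-\frac{|E|^3}{12}\Bigr)\\
&+|E|\Bigl(\int_F(y-b_F)^2\dd y-\frac{|F|^3}{12}\Bigr).
\end{align*}
Hence $\D(E,F)\ge0$, with equality only if $E$ and $F$ are concentric intervals up to null sets.

We use a variant of Brock's flow~\cite{Br1} in which the speed is bounded.

\begin{lemma}\label{lem3-1}
Fix $R>0$. To each bounded open $E\subset\R$ and each $t\ge0$ one can assign an open set $E^t$ with the following properties.
\begin{enumerate}
\item[(i)] $|E^t|=|E|$, inclusions are preserved, and intervals centered at $0$ are fixed. If $x\in E^t$, there is a compact $A\subset E$ such that $x\in F^t$ for every bounded open $F\supset A$.
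\item[(ii)] If $[x-Rt,x+Rt]\subset E$, then $x\in E^t$. If $x\in E^t$, then $\operatorname{dist}(x,E)\le Rt$.
\item[(iii)] For every bounded nonincreasing function $\kappa\ge0$,
$$
\iint_{E^t\times F^t}\kappa(|x-y|)\dd x\dd y\ge\iint_{E\times F}\kappa(|x-y|)\dd x\dd y.
$$
\item[(iv)] If $E,F\subset(-R,R)$, then $\D(E^t,F^t)\le e^{-2t}\D(E,F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $A$ elementary if it is a finite union of bounded open intervals with disjoint closures. Move each of its intervals rigidly, with the center obeying
$$
\dot c=-\max\{-R,\min\{c,R\}\}.
$$
When intervals touch, merge them into one and continue. Denote the resulting set by $A(t)$. Its measure is constant, and its endpoints move with speed at most $R$.

Between merging times, the distance of any two centers is nonincreasing, even if they belong to different elementary sets. An inclusion $I\subset I'$ of intervals means $|c-c'|\le(|I'|-|I|)/2$, so it persists. If two intervals of the smaller set touch, the intervals containing them coincide or touch as well. Thus the flow preserves inclusions. The integral of $\kappa(|x-y|)$ over $I\times I'$ is a nonincreasing function of $|c-c'|$, which gives (iii) for elementary sets.

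Let $A,A'\subset(-R,R)$ be elementary. They remain in $(-R,R)$, where $\dot c=-c$. If their intervals have lengths $\ell_i,\ell_j'$ and centers $c_i,c_j'$, then
$$
\iint_{A\times A'}(x-y)^2=\sum_{i,j}\ell_i\ell_j'(c_i-c_j')^2+\frac1{12}\Bigl(|A'|\sum_i\ell_i^3+|A|\sum_j(\ell_j')^3\Bigr).
$$
Since $\sum_i\ell_i^3\le|A|^3$, and likewise for $A'$, between merging times we have
$$
\frac{\mathrm d}{\mathrm dt}\D(A(t),A'(t))=-2\sum_{i,j}\ell_i\ell_j'(c_i-c_j')^2\le-2\D(A(t),A'(t)).
$$
This proves (iv) for elementary sets.

In general, let $E^t$ be the union of the sets $A(t)$ over all elementary $A\Subset E$. It is the increasing union of $A_n(t)$ for an exhaustion $(A_n)$ of $E$, and all four properties follow.
\end{proof}

Let $0\le u\in\Dsp$ be continuous and tend to zero at infinity. Write $x=(x_1,x')$ and $E_a(x'):=\{x_1:u(x_1,x')>a\}$ for $a>0$; the variable $x'$ is absent if $N=1$. Define
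$$
u^t(x):=\sup\{a>0:x_1\in E_a(x')^t\},\qquad\sup\emptyset:=0.
$$
By Lemma~\ref{lem3-1}(i), the set $\{u^t>a\}$ is open and has slices $E_a(x')^t$. Thus $u^t$ and $u$ are equimeasurable. By (ii),
\begin{equation}\label{3-1}
|u^t(x)-u(x)|\le\max_{|\tau|\le Rt}|u(x+\tau e_1)-u(x)|.
\end{equation}
For $\alpha>0$, set
$$
\D_\alpha(u):=\int_\alpha^\infty\!\!\int_\alpha^\infty|a-b|^{p-2}\iint\D\bigl(E_a(x'),E_b(y')\bigr)\dd x'\dd y'\dd a\dd b.
$$

\begin{proposition}\label{prop3-2}
Let $u$ be as above, let $\alpha>0$, and choose $R$ so that $\{u>\alpha\}\subset B_R$. Then $u^t\in\Dsp$, and there is $c=c(N,s,p,R)>0$ such that
\begin{equation}\label{3-2}
\E(u)-\E(u^t)\ge c(1-e^{-2t})\D_\alpha(u)\qquad\text{for all }t\ge0.
\end{equation}
\end{proposition}
\begin{proof}
For a bounded radial kernel $k$ and $a,b>0$, let
$$
G_k(a,b):=\iint_{\{u^t>a\}\times\{u^t>b\}}k(x-y)-\iint_{\{u>a\}\times\{u>b\}}k(x-y).
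$$
If $k\ge0$ is radially nonincreasing, then $G_k\ge0$, by Lemma~\ref{lem3-1}(iii) on each pair of slices.

Let $0<\varepsilon<\min\{1,\alpha\}$ and $P(z):=(4R^2-|z|^2)^+$. The kernels $K_\varepsilon-K_1$ and $K_1-cP$ are nonnegative and radially nonincreasing for a small $c=c(N,s,p,R)$. For $a,b>\alpha$, all four sets above lie in $B_R$, where $P(x-y)=4R^2-|x'-y'|^2-(x_1-y_1)^2$. By Lemma~\ref{lem3-1}(iv),
\begin{equation}\label{3-3}
G_{K_\varepsilon}\ge G_{K_1}\ge cG_P\ge c(1-e^{-2t})\iint\D\bigl(E_a(x'),E_b(y')\bigr)\dd x'\dd y'.
\end{equation}
The functions $w:=(u-\varepsilon)^+$ and $\widetilde w:=(u^t-\varepsilon)^+$ have the same finite $L^p$-norm, and $K_\varepsilon$ is integrable. From the identity
$$
A^p+B^p-|A-B|^p=p(p-1)\int_0^A\!\!\int_0^B|a-b|^{p-2}\dd b\dd a\qquad(A,B\ge0)
$$
we therefore obtain
$$
\iint\bigl(|\delta w|^p-|\delta\widetilde w|^p\bigr)K_\varepsilon(x-y)\dd x\dd y=p(p-1)\int_\varepsilon^\infty\!\!\int_\varepsilon^\infty|a-b|^{p-2}G_{K_\varepsilon}(a,b)\dd a\dd b.
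$$
Discard the levels below $\alpha$ and insert~\eqref{3-3}. Monotone convergence as $\varepsilon\downarrow0$ yields~\eqref{3-2}.
\end{proof}

\section{Proof of Theorem~\ref{thm1-1}}\label{s4}
We compare the lower bound~\eqref{3-2} with the upper bound that comes from the equation.

\begin{proof}[Proof of Theorem~\ref{thm1-1}]
By Lemma~\ref{lem2-1}, Proposition~\ref{prop3-2} applies to $u$. Fix $\alpha$ and $R$ as in that proposition. Convexity of $\E$, equation~\eqref{1-3} and the identity $\norm{u^t}_q=\norm{u}_q$ give
\begin{equation}\label{4-1}
\begin{aligned}
\E(u)-\E(u^t)&\le-p\int u^{q-1}(u^t-u)=\frac pq\int\bigl((u^t)^q-u^q-qu^{q-1}(u^t-u)\bigr)\\
&\le C\int(u+u^t)^{q-2}|u^t-u|^2.
\end{aligned}
\end{equation}
We claim that the last integral is $o(t)$ as $t\to0$. If $p<2$, then $|u^t-u|\le Ctu$ by~\eqref{3-1} and Proposition~\ref{prop2-3}(i), and the integral is $O(t^2)$.

If $p\ge2$, the integral is at most $C\norm{u^t-u}_p^2$, by H\"older's inequality and equimeasurability. Put $\tau_j:=2^{-j}Rt$. Expanding $\tau/(Rt)$ in binary digits, we see that the maximum in~\eqref{3-1} is bounded by
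$$
\sum_{j\ge0}\ \max_{|i|\le2^j}\bigl|\Delta_{\tau_je_1}u(x+i\tau_je_1)\bigr|.
$$
By Proposition~\ref{prop2-3}(ii), $\norm{u^t-u}_p\le C\sum_j2^{j/p}\tau_j^\theta\le Ct^\theta$, because $\theta>\frac12\ge\frac1p$. The claim follows.

Comparing with~\eqref{3-2}, we find that $\D_\alpha(u)=0$ for every $\alpha>0$. By Fubini's theorem, almost all nonempty slices $E_a(x')$ are, up to null sets, intervals with one common center. So $u$ is symmetric about a hyperplane orthogonal to $e_1$ and nonincreasing away from it. The same is true in every direction. All these hyperplanes contain the barycenter of $(u-\alpha)^+$, for any fixed $\alpha\in(0,\max u)$. Hence $u$ is radially nonincreasing about that point, which we take as the origin.

Finally, suppose that $u=a$ on an annulus $r_1<|x|<r_2$. Then $a>0$, and for $r_1<r<r_2$ the equation reads
$$
\int_{|y|>r_2}(a-u(y))^{p-1}\K(r,|y|)\dd y-\int_{|y|<r_1}(u(y)-a)^{p-1}\K(|y|,r)\dd y=a^{q-1}.
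$$
The left-hand side is strictly increasing in $r$ by Lemma~\ref{lem2-4}, a contradiction.
\end{proof}

\section{The linear equation for a difference of solutions}\label{s5}
In Sections~\ref{s5}--\ref{s7} we assume that $1<p<2$. All functions are radial, and all positive solutions are centered at the origin. For $a,b\ge0$ with $a+b>0$, let
$$
\Psi(a,b):=\frac{a^{p-1}-b^{p-1}}{a-b}=(p-1)\int_0^1\bigl(\theta a+(1-\theta)b\bigr)^{p-2}\dd\theta.
$$
This function is continuous, decreasing in each variable and homogeneous of degree $p-2$. Moreover, $\Psi(a,b)\asymp(a+b)^{p-2}$ and $\Psi(a,0)=a^{p-2}$. Its logarithm is supermodular, as the next lemma shows.

\begin{lemma}\label{lem5-1}
All second partial derivatives of $L:=\log\Psi$ are nonnegative on $(0,\infty)^2$, and
\begin{equation}\label{5-1}
a|L_a|+b|L_b|=a^2L_{aa}+2abL_{ab}+b^2L_{bb}=2-p.
\end{equation}
\end{lemma}
\begin{proof}
As an integral of log-convex functions, $\Psi$ is log-convex, so $L_{aa},L_{bb}\ge0$. With $t:=\frac12\log(a/b)$ we have $\Psi=(ab)^{(p-2)/2}\sinh((p-1)t)/\sinh t$. For $t\ne0$ it follows that
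$$
4abL_{ab}=\frac{(p-1)^2}{\sinh^2((p-1)t)}-\frac1{\sinh^2t}\ge0,
$$
because $0<p-1<1$. The identities~\eqref{5-1} express homogeneity.
\end{proof}

For a symmetric kernel $J(r,\rho)\ge0$, write
$$
\B_J(\phi,\psi):=\frac12\iint\delta\phi\,\delta\psi\,J(|x|,|y|)\dd x\dd y,\qquad\B_J(\phi):=\B_J(\phi,\phi).
$$
Let $u,v\in\Dsp$ be continuous and nonincreasing, with $u$ strictly decreasing. The \emph{kernel of the pair} $(u,v)$ is
\begin{equation}\label{5-2}
J(r,\rho):=\Psi\bigl(|u(r)-u(\rho)|,|v(r)-v(\rho)|\bigr)\K(r,\rho).
\end{equation}
It is monotone by Lemma~\ref{lem2-4}. Let $W$ be the space of radial $\phi\in L^q$ with $\B_J(\phi)<\infty$, normed by $\B_J^{1/2}$. By~\eqref{2-2} with $\omega=|\delta(u+v)|$, it is a Hilbert space embedded in $\Dsp$, and the embedding constant is controlled by $\E(u)+\E(v)$. We have $u,v\in W$ and
\begin{equation}\label{5-3}
\B_J(u-v,\psi)=\iint\bigl(\Phi(\delta u)-\Phi(\delta v)\bigr)\delta\psi\dd\mu\qquad(\psi\in W).
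\end{equation}

Monotone kernels preserve radial monotonicity. This is the stochastic monotonicity familiar from the theory of Markov chains.

\begin{lemma}\label{lem5-2}
Let $J$ be any monotone kernel, let $\kappa>0$, and let $\mathcal H$ be the space of radial $\phi\in L^2$ with $\B_J(\phi)<\infty$. Let $F\ge0$ be bounded, nonincreasing and compactly supported. Then the solution $\phi\in\mathcal H$ of
$$
\B_J(\phi,\psi)+\kappa\int\phi\psi=\int F\psi\qquad(\psi\in\mathcal H)
$$
is nonnegative, bounded and nonincreasing.
\end{lemma}
\begin{proof}
The kernels $J_n:=\min\{J,n\}\mathbf1_{\{r,\rho<n\}}$ are monotone and increase to $J$. Let $M:=2n|B_n|$ and
$$
T\phi(x):=M\phi(x)-\int(\phi(x)-\phi(y))J_n(|x|,|y|)\dd y.
$$
The function $T\mathbf1_{B_t}$ equals $M-\int_{B_t^c}J_n\dd y\ge M/2$ in $B_t$ and $\int_{B_t}J_n\dd y\le M/2$ outside. Both expressions are nonincreasing in $|x|$. So $T$ preserves the cone of nonnegative nonincreasing functions. Its norm on $L^2$ and on $L^\infty$ is at most $M$. The solution for $J_n$ is therefore $\phi_n=\sum_{i\ge0}(M+\kappa)^{-i-1}T^iF$. It lies in the cone and is bounded in $L^2\cap L^\infty$ uniformly in $n$.

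Let $\phi$ be a weak limit point in $L^2$. Each $\phi_n$ minimizes $\B_{J_n}(\psi)+\int(\kappa\psi^2-2F\psi)$. Since each $\B_{J_m}$ is weakly lower semicontinuous and $\B_{J_m}\uparrow\B_J$, the function $\phi$ minimizes the same functional with $J$ in place of $J_n$. It is thus the solution.
\end{proof}

We now separate the regularized kernel $K_1$ from $J$. The remainder is still monotone, and $K_1$ turns monotonicity into a quantitative bound.

\begin{proposition}\label{prop5-3}
If $u$ is a positive solution, then $-u'\asymp1$ a.e.\ on each compact subinterval of $(0,\infty)$.
\end{proposition}
\begin{proof}
The upper bound follows from Proposition~\ref{prop2-3}(i). For the lower bound, take $0\le\chi\in C_c^\infty(\R)$, $\chi\not\equiv0$, and an integer $m\ge2/(p-1)$. Set $\beta(r):=\int_{\log r}^\infty\chi^m$. As $\chi$ is arbitrary, it suffices to show that $u-\epsilon\beta$ is nonincreasing for small $\epsilon>0$.

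\emph{Step 1: the barrier.} Let $b(\tau,t):=\int_0^1\chi(\tau+\theta t)^m\dd\theta$, so that $\beta(e^\tau)-\beta(e^{\tau+t})=t\,b(\tau,t)$. Jensen's inequality gives $|Db|\le Cb^{1-1/m}$ and $|D^2b|\le Cb^{1-2/m}$. Consequently $P:=b^{p-1}$ belongs to $W^{2,\infty}(\R^2)$.

The function $\omega(t):=|S^{N-1}|e^{Nt}\K(1,e^t)$ is $O(|t|^{-1-sp})$ near zero, decays exponentially at $\pm\infty$, and satisfies $\omega(-t)=e^{spt}\omega(t)$. Taking the principal value with respect to $|\log(|y|/|x|)|$, we find that $\Gamma:=(-\Delta_p)^s\beta$ is given by
$$
\Gamma(e^\tau)=e^{-sp\tau}\int_0^\infty t^{p-1}\bigl(P(\tau,t)\omega(t)-P(\tau,-t)\omega(-t)\bigr)\dd t.
$$
The integrand and its $\tau$-derivative are $O(t^{p-1-sp})$ near zero, so $\Gamma$ is locally Lipschitz on $(0,\infty)$. For small and for large $r$, the function $\beta$ is locally constant. There $\Gamma$ is bounded, and it is nondecreasing by Lemma~\ref{lem2-4}. Also $\Gamma\to0$ at infinity.

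The truncation defining the principal value is symmetric in $x,y$, and the truncated integrals converge boundedly. Hence $\iint\Phi(\delta\beta)\delta\psi\dd\mu=\int\Gamma\psi$ for bounded compactly supported radial $\psi\in\Dsp$.

\emph{Step 2: splitting the kernel.} Let $0<\epsilon\le1$, $w:=u-\epsilon\beta$, and let $J$ be the kernel of $(u,\epsilon\beta)$. With $c_0:=\frac12\Psi(u(0),\beta(0))$, the factor $\Psi$ in~\eqref{5-2} is at least $2c_0$. By Lemma~\ref{lem2-4},
$$
J':=J-c_0\K_1=(\Psi-c_0)\K+c_0(\K-\K_1)
$$
is monotone, and $J/2\le J'\le J$. Put $\kappa:=c_0\norm{K_1}_1$. For bounded compactly supported $\psi\in W$, identity~\eqref{5-3} becomes
\begin{equation}\label{5-4}
\B_{J'}(w,\psi)+\kappa\int w\psi=\int F\psi,\qquad F:=u^{q-1}-\epsilon^{p-1}\Gamma+c_0K_1*(u-\epsilon\beta).
\end{equation}
Let $\gamma(r):=r(1+r)^{-N-sp-2}$. Uniformly for $r>0$ and for $t$ in a compact subset of $(0,\infty)$,
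$$
-(K_1*\mathbf1_{B_t})'(r)=\int_{\partial B_t\cap\{y_1>0\}}\bigl(K_1(re_1-y)-K_1(re_1+y)\bigr)\frac{y_1}t\dd\mathcal H^{N-1}\asymp\gamma(r).
$$
The layer-cake formula gives $(K_1*u)'\le-c\gamma$ and $(K_1*\beta)'\ge-C\gamma$, and Step~1 gives $\Gamma'\ge-C\gamma$. So $F$ is nonincreasing when $\epsilon$ is small. It is bounded and tends to zero at infinity.

\emph{Step 3: comparison.} Let $w_n$ be the solution in Lemma~\ref{lem5-2} for $J'$, $\kappa$ and $(F-1/n)^+$. The functions $(\pm(w-w_n)-1/(n\kappa))^+$ are bounded and compactly supported, and belong to $W$. Using them in~\eqref{5-4} and in the equation for $w_n$, we get $|w-w_n|\le1/(n\kappa)$. As $w_n$ is nonincreasing, so is $w$.
\end{proof}

Let $\mathcal C$ be the space of radial functions in $C_c^\infty(\R^N)$ that are constant near the origin.

\begin{lemma}\label{lem5-4}
Let $J$ be the kernel of a pair of positive solutions. Then $\mathcal C$ is a dense subspace of $W$. For a.e.\ $r<\rho$ in any compact subinterval of $(0,\infty)$,
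\begin{equation}\label{5-5}
\partial_r\log J\asymp-\partial_\rho\log J\asymp\frac1{\rho-r},\qquad-\partial_r\partial_\rho\log J\asymp\frac1{(\rho-r)^2}.
\end{equation}
\end{lemma}
\begin{proof}
By Proposition~\ref{prop5-3}, both arguments of $\Psi$ in~\eqref{5-2} are comparable to $\rho-r$, and $-u',-v'\asymp1$. Thus~\eqref{5-5} follows from the chain rule and Lemmas~\ref{lem2-4} and~\ref{lem5-1}. We also get $J\asymp|r-\rho|^{-1-2\sigma}$ on compact subintervals, where $2\sigma:=2-p+sp\in(0,2)$.

Consider functions $\phi$ that are constant on $B_{2a}$ and vanish outside $B_b$, where $0<2a<b$. For these, $\B_J(\phi)$ is bounded above by a multiple of the squared $H^\sigma(a,2b)$-norm of the profile, and below by a multiple of its squared seminorm. Indeed, $\Psi$ is bounded and $|x-y|\ge a$ on the remaining pairs with $\delta\phi\ne0$. It follows that $\mathcal C\subset W$ and, by mollifying the profile, that every such $\phi\in W$ lies in the closure of $\mathcal C$.

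Next let $\phi\in W$ be nonnegative, bounded and nonincreasing. Its truncations $(\min\{\phi,\sup\phi-\epsilon\}-\epsilon)^+$ are of the type just considered, and converge to $\phi$ in $W$ by dominated convergence. The solutions in Lemma~\ref{lem5-2} with $\kappa=1$ and $F=\mathbf1_{B_t}$, $t>0$, therefore lie in the closure of $\mathcal C$. They span a dense subspace of $\mathcal H=W\cap L^2$, since a function orthogonal to all of them has integral zero over every $B_t$. Finally, $W\cap L^2$ is dense in $W$ by truncation.
\end{proof}

\section{Oscillation of second eigenfunctions}\label{s6}
Fix positive solutions $u,v$. Let $J$ be their kernel, and put $\B:=\B_J$, $h:=u+v$ and
$$
V:=\frac{u^{q-1}-v^{q-1}}{u-v}=\Theta(u,v)h^{p-2}\asymp h^{q-2}.
$$
Here $\Theta$ is continuous on $[0,\infty)^2$ and homogeneous of degree $q-p$, so $\Theta(u,v)$ belongs to $L^{q/(q-p)}$, the dual of $L^{q/p}$.

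The embedding of $W$ into $L^2(V\dd x)$ is compact. Indeed, if $\phi_n$ is bounded in $W$ and tends to $\phi$ a.e., then $h^{p-2}(\phi_n-\phi)^2$ is bounded in $L^{q/p}$ by~\eqref{2-5}, and so tends weakly to zero. Hence the problem
\begin{equation}\label{6-1}
\B(\phi,\psi)=\nu\int V\phi\psi\dd x\qquad(\psi\in W)
\end{equation}
has eigenvalues $0<\nu_1\le\nu_2\le\cdots$ tending to infinity. Since $\B(|\phi|)<\B(\phi)$ when $\phi$ changes sign, first eigenfunctions have one sign, and therefore $\nu_1<\nu_2$. By~\eqref{5-3}, if $u\ne v$, then $u-v$ is an eigenfunction with eigenvalue $1$.

We say that $\phi$ has \emph{at least $n$ sign changes} if there are bounded sets $A_0<A_1<\dots<A_n$ of positive measure in $(0,\infty)$ on which $\phi$ has alternating strict signs. The presence of a given sign pattern is an open condition for local convergence in measure. If $\phi$ has exactly $n$ sign changes, then $(0,\infty)$ splits into $n+1$ intervals on which, alternately, $\phi\ge0$ and $\phi\le0$ a.e.

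\begin{proposition}\label{prop6-1}
Every eigenfunction for $\nu_2$ has at most two sign changes.
\end{proposition}
\begin{proof}
We approximate~\eqref{6-1} by the matrix problems of Lemma~\ref{lemA-1}. To reach \emph{every} element of the eigenspace $E$ in the limit, we first perturb the form. The strict inequalities~\eqref{5-5} leave room for this.

\emph{Step 1: selecting the eigenfunction.} Let $0\ne\phi\in E$. As $E$ is finite-dimensional, there is $\chi\in C_c^\infty(0,\infty)$ such that $\int\chi\psi\dd x=\int V\phi\psi\dd x$ for all $\psi\in E$. For $\tau>0$ let $J^\tau(r,\rho):=J(r,\rho)+\tau\chi(r)\chi(\rho)$ and
\begin{equation}\label{6-2}
\mathcal Q(\psi):=\B(\psi)-\tau\Bigl(\int\chi\psi\Bigr)^2=\B_{J^\tau}(\psi)-\tau\Bigl(\int\chi\Bigr)\int\chi\psi^2.
\end{equation}
This is a bounded perturbation of rank one in $L^2(V\dd x)$. Its restriction to $E$ is a negative multiple of the projection onto $\phi$. By first-order perturbation theory, the second eigenvalue of $\mathcal Q$ is simple for small $\tau$, and a suitably normalized eigenfunction $\phi^\tau$ tends to $\phi$ as $\tau\to0$. It suffices to prove the assertion for $\phi^\tau$.

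Write $J^\tau=J(1+\tau\Xi)$ with $\Xi:=\chi(r)\chi(\rho)/J$. The function $\Xi$ is bounded and has compact support in $(0,\infty)^2$. By~\eqref{5-5}, its first derivatives are $O((\rho-r)^{-1})$ and its mixed derivative is $O((\rho-r)^{-2})$. So, for small $\tau$, we have $J/2\le J^\tau\le2J$, and $J^\tau$ also satisfies~\eqref{5-5}. Integrating, we see that $J^\tau$ is strictly monotone and that
\begin{equation}\label{6-3}
J^\tau(r,\rho)J^\tau(r',\rho')<J^\tau(r,\rho')J^\tau(r',\rho)\qquad(0\le r<r'<\rho<\rho').
\end{equation}

\emph{Step 2: restriction to a ball.} Let $W_R$ consist of the functions in $W$ that vanish outside $B_R$. The union of these spaces is dense in $W$ by Lemma~\ref{lem5-4}. By the min-max principle and compactness, the second eigenvalue of $\mathcal Q$ on $W_R$ is simple for large $R$, and its eigenfunction converges to $\phi^\tau$ after normalization. We may thus work on $W_R$ with $R$ fixed. Note that $V\asymp1$ on $B_R$.

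\emph{Step 3: regularizing the kernel.} Let $\varepsilon_n:=2^{-n}R$ and $A_i:=\{(i-1)\varepsilon_n\le|x|<i\varepsilon_n\}$. Define a symmetric kernel $J_n$ by
$$
J_n:=J^\tau\bigl((i-1)\varepsilon_n,l\varepsilon_n\bigr)\quad\text{on }A_i\times A_l\ \ (i<l),\qquad J_n:=0\quad\text{on }A_i\times A_i.
$$
Then $J_n\uparrow J^\tau$ off the diagonal. Let $\mathcal Q_n$ be the last expression in~\eqref{6-2} with $J_n$ in place of $J^\tau$, restricted to the span of $\mathbf1_{A_1},\dots,\mathbf1_{A_{2^n}}$. Normalize this basis in $L^2(V\dd x)$. The off-diagonal entries of the matrix of $-\mathcal Q_n$ are then the values of $J_n$ multiplied by factors $c_ic_l>0$. By strict monotonicity and~\eqref{6-3}, this matrix satisfies~\eqref{A-1}. By Lemma~\ref{lemA-1}, second eigenfunctions of $\mathcal Q_n$ have at most two sign changes.

It remains to pass to the limit. If $\psi\in W_R$, its averages over the sets $A_i$ define step functions $\bar\psi_n\to\psi$ in $L^2$, and $\B_{J_n}(\bar\psi_n)\le\B_{J^\tau}(\psi)$ by Jensen's inequality.

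Conversely, let $\psi_n\rightharpoonup\psi$ in $L^2(B_R)$ with $\B_{J_n}(\psi_n)\le C$. As the kernels increase, $\B_{J^\tau}(\psi)\le\liminf\B_{J_n}(\psi_n)$, so $\psi\in W_R$. We show that the convergence is strong. For fixed $m$, the form $\B_{J_m}$ on $L^2(B_R)$ differs by a form of finite rank from multiplication by $d_m(x):=\int J_m\dd y$. Take the annuli of level $m$, and let $x\in A_i$ and $|x_i|=(i-1)\varepsilon_m$. Since $J^\tau\ge c\K$ and $|A_l|\ge c|A_{l+1}|$,
$$
d_m(x)\ge c\int_{|y|>(i+1)\varepsilon_m}K(x_i-y)\dd y\ge c\varepsilon_m^{-sp}.
$$
From $\B_{J_m}(\psi_n-\psi)\le4C$ for $n\ge m$, we get $\limsup_n\norm{\psi_n-\psi}_2^2\le C'\varepsilon_m^{sp}$ for every $m$.

These facts and the min-max principle show that the eigenvalues of $\mathcal Q_n$ converge to those of $\mathcal Q$ on $W_R$. The second one is simple, so the normalized second eigenfunctions converge in $L^2$ up to sign. The bound on sign changes passes to the limit.
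\end{proof}

The sign of an eigenfunction near infinity is related to the quantity $\M(\phi):=\int V\phi\dd x$.

\begin{lemma}\label{lem6-2}
Let $\phi$ be an eigenfunction of~\eqref{6-1}. Then $V\phi\in L^1$. If $\phi\le0$ outside a ball $B_{r_0}$, then $\M(\phi)\le0$. If in addition $\phi\ge0$ in $B_{r_0}$, then $\M(\phi)<0$.
\end{lemma}
\begin{proof}
Let $\psi_t:=\max\{-t,\min\{\phi,t\}\}$ and $I(t):=\int_{\{|\phi|>t\}}V|\phi|$. Testing~\eqref{6-1} with $\psi_t$ gives $\B(\psi_t)\le\nu\int V\psi_t^2+\nu tI(t)$. We split the integral at $h=\sqrt t$. Since $h^{q-1}\in L^1$, inequality~\eqref{2-5} gives
$$
\int V\psi_t^2\le Ct^{3/2}+Ct^\gamma\B(\psi_t),\qquad\gamma:=\frac{q-p}{2q}<\frac12.
$$
For small $t$ it follows that $I(t)-I(2t)\le\frac2t\int V\psi_t^2\le Ct^\gamma(1+I(t))$. Iterating along $t=2^{-n}$ shows that $I$ is bounded, so $V\phi\in L^1$.

Let $\eta_R$ minimize $\B$ among the functions in $W$ that are at least $1$ on $B_R$. Then $0\le\eta_R\le1$, $\eta_R=1$ on $B_R$, and $\B(\eta_R,\psi)\ge0$ for $0\le\psi\in W$. Suppose that $\phi\le0$ outside $B_{r_0}$. For $0\le\zeta\in\mathcal C$, the function $\widetilde\phi:=\max\{\phi,-\zeta\}$ has compact support. For large $R$ we therefore have
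\begin{equation}\label{6-4}
\nu\int V\phi\eta_R=\B(\eta_R,\phi)\le\B(\eta_R,\widetilde\phi)=\int\kappa_R\widetilde\phi,
\end{equation}
where $\kappa_R(r):=\int_{|y|>R}(1-\eta_R(y))J(r,|y|)\dd y>0$. As $R\to\infty$, $\kappa_R\to0$ uniformly on bounded sets. This proves $\M(\phi)\le0$.

Suppose also that $\phi\ge0$ in $B_{r_0}$ and that $\M(\phi)=0$. Let $m(r):=\Psi(u(r),v(r))$. The ratio
$$
\frac Vm=\frac{u^{q-1}-v^{q-1}}{u^{p-1}-v^{p-1}}
$$
is a difference quotient of the strictly convex function $t^{(q-1)/(p-1)}$, so it is strictly decreasing in $r$. Hence
$$
\int m\phi=\int\Bigl(\frac mV-\frac mV(r_0)\Bigr)V\phi\in[-\infty,0).
$$
Choose $\zeta$ so that $\int m\widetilde\phi<0$. By Lemma~\ref{lem5-1}, $L_a$ and $L_b$ are nondecreasing in both variables. Therefore $\Psi(u(r)-u(\rho),v(r)-v(\rho))/m(r)$ is nondecreasing in $r<\rho$, and $\kappa_R/m$ is nondecreasing on $(0,R)$. It follows that
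$$
\int\kappa_R\widetilde\phi\le\frac{\kappa_R(r_0)}{m(r_0)}\int m\widetilde\phi<0.
$$
But the left-hand side of~\eqref{6-4} is at least $\nu\M(\phi)=0$, because $\phi\le0$ where $\eta_R<1$. This is a contradiction.
\end{proof}

If a second eigenfunction $\phi$ has two sign changes, let $\varsigma(\phi)=1$ when its sign pattern is $(+,-,+)$, and $\varsigma(\phi)=-1$ when it is $(-,+,-)$.

\begin{proposition}\label{prop6-3}
The following statements hold.
\begin{enumerate}
\item[(i)] A second eigenfunction $\phi$ with $\M(\phi)=0$ has exactly two sign changes. Let $\phi_n$ be second eigenfunctions, possibly for other pairs of positive solutions with weights $V_n$, such that $\phi_n\to\phi$ locally in measure. Then, for large $n$, $\phi_n$ has two sign changes, $\varsigma(\phi_n)=\varsigma(\phi)$, and $\varsigma(\phi)\int V_n\phi_n\ge0$.
\item[(ii)] $\nu_2<\nu_3$.
\end{enumerate}
\end{proposition}
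\begin{proof}
(i) If $\M(\phi)=0$, then $\phi$ changes sign, and Lemma~\ref{lem6-2} applied to $\pm\phi$ excludes a single change. By Proposition~\ref{prop6-1} there are exactly two. For large $n$, the function $\phi_n$ contains the sign pattern of $\phi$, and by the same proposition it has no further sign change. So $\varsigma(\phi)\phi_n\ge0$ near infinity, and Lemma~\ref{lem6-2} gives the last assertion.

(ii) Suppose that the eigenspace $E$ of $\nu_2$ has dimension at least two, and choose $0\ne\phi\in E$ with $\M(\phi)=0$. For $\psi\in E$, part (i) applied to $\phi+t\psi$ gives $\varsigma(\phi)\,t\,\M(\psi)\ge0$ for all small $t$ of either sign. Thus $\M$ vanishes on $E$. By (i) again, $\varsigma$ is then defined and locally constant on the connected set $E\setminus\{0\}$. This contradicts $\varsigma(-\phi)=-\varsigma(\phi)$.
\end{proof}

\section{Proof of Theorem~\ref{thm1-2}}\label{s7}
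By Theorem~\ref{thm1-1}, we may translate $u$ and $v$ so that both are radial and strictly decreasing. Denote by $\B_\lambda$, $V_\lambda$, $h_\lambda$ and $\nu_i(\lambda)$ the objects of Section~\ref{s6} for the pair $(u_\lambda,v)$. Since $\E(u_\lambda)=\E(u)$, inequalities~\eqref{2-2} and~\eqref{2-5} give
\begin{equation}\label{7-1}
\E(\phi)^{2/p}+\norm{h_\lambda^{p-2}\phi^2}_{q/p}\le C\B_\lambda(\phi),
\end{equation}
with $C$ independent of $\lambda$.

\begin{lemma}\label{lem7-1}
Each $\nu_i(\lambda)$ is continuous on $(0,\infty)$, and $\nu_2(\lambda)=1$ for all large $\lambda$.
\end{lemma}
\begin{proof}
The kernel of $(u_\lambda,v)$ is bounded by a fixed multiple of the kernel of $(v,v)$. By dominated convergence, $\B_\lambda(\phi)$ and $\int V_\lambda\phi^2$ are continuous in $\lambda$ for $\phi\in\mathcal C$. Lemma~\ref{lem5-4} and the min-max principle show that $\nu_i$ is upper semicontinuous.

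Now let $\lambda_n\to\lambda\in(0,\infty)$, and take orthonormal eigenfunctions $\phi_{1,n},\dots,\phi_{i,n}$ for the first $i$ eigenvalues at $\lambda_n$. By~\eqref{7-1}, they converge a.e.\ along a subsequence, and the products $h_{\lambda_n}^{p-2}\phi_{j,n}\phi_{l,n}$ converge weakly in $L^{q/p}$. Moreover, $\Theta(u_{\lambda_n},v)\to\Theta(u_\lambda,v)$ in $L^{q/(q-p)}$. So the limits are orthonormal in $L^2(V_\lambda\dd x)$. Fatou's lemma, applied to their linear combinations, gives lower semicontinuity of $\nu_i$.

We claim that $\nu_3(\lambda)>1$ for large $\lambda$. If not, there are $\lambda_n\to\infty$ and $\phi_n$ such that
$$
\B_{\lambda_n}(\phi_n)\le1=\int V_{\lambda_n}\phi_n^2,\qquad\int v^{q-1}\phi_n=\int u_{\lambda_n}^{q-1}\phi_n=0.
$$
The dilates $\psi_n:=\lambda_n^{-N/q}\phi_n(\cdot/\lambda_n)$ satisfy the corresponding relations for the pair $(u,v_{1/\lambda_n})$. Along a subsequence, $\phi_n\to\phi$ and $\psi_n\to\psi$ a.e.\ and weakly in $L^q$. Thus $\int v^{q-1}\phi=\int u^{q-1}\psi=0$.

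Let $r_n:=\lambda_n^{-1/2}$. Outside $B_{r_n}$ we have $u_{\lambda_n}\to0$ in $L^q$ and, by monotonicity, pointwise. The weak convergence argument above then gives
$$
\int_{B_{r_n}^c}V_{\lambda_n}\phi_n^2\to\int v^{q-2}\phi^2.
$$
After rescaling, the integral over $B_{r_n}$ tends to $\int u^{q-2}\psi^2$ in the same way. Apply Fatou's lemma on $B_{r_n}^c\times B_{r_n}^c$ and, after rescaling, on $B_{r_n}\times B_{r_n}$. Since $\Psi(a,0)=a^{p-2}$, we obtain
$$
\iint|\delta v|^{p-2}|\delta\phi|^2\dd\mu+\iint|\delta u|^{p-2}|\delta\psi|^2\dd\mu\le1=\int v^{q-2}\phi^2+\int u^{q-2}\psi^2.
$$
One of $\phi,\psi$ is nonzero, and it changes sign. Replacing $\phi,\psi$ by their moduli therefore makes the inequality strict, which contradicts~\eqref{2-3}. This proves the claim.

For large $\lambda$, the function $u_\lambda-v$ is positive at the origin and negative on the unit sphere. So $1$ is an eigenvalue different from $\nu_1(\lambda)$ and smaller than $\nu_3(\lambda)$. It must be $\nu_2(\lambda)$.
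\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1-2}]
Suppose that $u_\lambda\ne v$ for every $\lambda>0$. Then $1$ is an eigenvalue for every $\lambda$, with eigenfunction $u_\lambda-v$. The set $\{\lambda:\nu_2(\lambda)=1\}$ is nonempty and closed by Lemma~\ref{lem7-1}. It is also open. Indeed, at each of its points we have $\nu_1<1<\nu_3$ by Proposition~\ref{prop6-3}(ii), and these inequalities persist nearby. Hence $u_\lambda-v$ is a second eigenfunction for all $\lambda>0$.

By Lemma~\ref{lem2-1},
$$
\int V_\lambda(u_\lambda-v)\dd x=\lambda^{-N/q}\int u^{q-1}\dd x-\int v^{q-1}\dd x.
$$
This quantity vanishes at some $\lambda_0$, is positive for $\lambda<\lambda_0$, and is negative for $\lambda>\lambda_0$. On the other hand, Proposition~\ref{prop6-3}(i) with $\phi=u_{\lambda_0}-v$ shows that it cannot take both signs arbitrarily close to $\lambda_0$. This contradiction proves that $v=u_\lambda$ for some $\lambda$.
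\end{proof}

\section{Scope of the main theorems}\label{s8}
We close by recording what the proofs do not cover. Both theorems concern solutions of finite energy, and we make no claim without that assumption.

\subsection{The condition on \texorpdfstring{$s$}{s}}
Condition~\eqref{1-4} is used only in Proposition~\ref{prop2-3}(ii). For $p>2$, the iteration in its proof has the fixed point $\theta=sp/(p-2)$, and~\eqref{1-4} says that this number exceeds $\frac12$. This is what makes the error in~\eqref{4-1} smaller than the gain in~\eqref{3-2}. The same threshold appears in the Pohozaev identity of Ortega~\cite{O}. We do not know whether symmetry holds when $s\le\frac12-\frac1p$.

\subsection{The condition \texorpdfstring{$p<2$}{p<2}}
The proof of Theorem~\ref{thm1-2} uses $p<2$ in the weighted inequalities of Lemma~\ref{lem2-2} and, more essentially, in Lemma~\ref{lem5-1}. For $p>2$, the function $\Psi$ is increasing, so it works against the monotonicity of $\K$ in~\eqref{5-2}. The inequalities~\eqref{5-5} are then no longer available, and our argument gives no uniqueness statement in that range.

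\appendix
\section{Sign changes of second eigenvectors}\label{appA}
For $n\ge4$, let $\mathcal U$ be the set of real symmetric $n\times n$ matrices with positive off-diagonal entries such that
\begin{equation}\label{A-1}
a_{ik}a_{jl}<\min\{a_{ij}a_{kl},\,a_{il}a_{jk}\}\qquad\text{whenever }i<j<k<l.
\end{equation}
If the indices are placed on a circle,~\eqref{A-1} says that the crossing pairing has the smallest product. There is no condition on the diagonal. The largest eigenvalue of such a matrix is simple, with a positive eigenvector, by the Perron--Frobenius theorem.

\begin{lemma}\label{lemA-1}
If $A\in\mathcal U$, then every eigenvector for the second largest eigenvalue of $A$ has at most two sign changes.
\end{lemma}
\begin{proof}
For a vector without zero entries, we count sign changes cyclically. For a second eigenvector this count is even and at least two.

\emph{Step 1: the count is never four.} Adding a multiple of the identity, we may assume that the second eigenvalue is zero. Suppose that $Ax=0$ and $x=f_1-f_2+f_3-f_4$, where the $f_i\ge0$ are nonzero and supported on four consecutive arcs. Put $m_{ij}:=f_i\cdot Af_j$, which is positive for $i\ne j$. Summing~\eqref{A-1} over the four arcs gives
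\begin{equation}\label{A-2}
m_{13}m_{24}<\min\{m_{12}m_{34},\,m_{14}m_{23}\}.
\end{equation}
Let $e:=f_1+f_3$. Since $Ae=A(f_2+f_4)$, the numbers $\alpha_i:=f_i\cdot Ae$ are positive. We normalize $x$ so that $e\cdot Ae=\alpha_1+\alpha_3=\alpha_2+\alpha_4=1$.

The vectors $g_i:=f_i-\alpha_ie$ satisfy $g_i\cdot Ae=0$. As $A$ has only one positive eigenvalue, $g_i\cdot Ag_i\le0$. Moreover, $Ag_3=-Ag_1$ and $Ag_4=-Ag_2$. Hence $m_{13}\ge\alpha_1\alpha_3$ and $m_{24}\ge\alpha_2\alpha_4$. With $\theta:=g_1\cdot Ag_2$, we also have
\begin{align*}
m_{12}&=\alpha_1\alpha_2+\theta,&m_{34}&=\alpha_3\alpha_4+\theta,\\
m_{14}&=\alpha_1\alpha_4-\theta,&m_{23}&=\alpha_2\alpha_3-\theta.
\end{align*}
Whatever the sign of $\theta$, the minimum in~\eqref{A-2} is at most $\alpha_1\alpha_2\alpha_3\alpha_4\le m_{13}m_{24}$. This is a contradiction.

\emph{Step 2: generic matrices.} The set $\mathcal U$ is open. It is connected, being convex in the coordinates $a_{ii}$ and $\log a_{ij}$, $i<j$. Let $\Sigma$ consist of the symmetric matrices that have a multiple eigenvalue or an eigenvector with two zero entries. This is a closed semialgebraic set of codimension at least two. For multiple eigenvalues this is the count of von Neumann and Wigner. In the other case, the eigenline, its eigenvalue and the restriction to the orthogonal complement account for $(n-3)+1+\frac12n(n-1)=\frac12n(n+1)-2$ parameters. Therefore $\mathcal U\setminus\Sigma$ is connected.

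Let $\mathcal G\subset\mathcal U\setminus\Sigma$ be the set where no eigenvector has a zero entry. It is dense by a similar count. Near any point of $\mathcal U\setminus\Sigma$, the second eigenvector can be chosen continuously, and at most one of its entries can change sign. The counts of nearby matrices in $\mathcal G$ thus differ by at most two. By Step~1, they are either all equal to two or all at least six. By connectedness, the same alternative holds everywhere.

To decide which, take $a_{ii}=0$ and $a_{ij}=\epsilon^{\sqrt{|i-j|}-1}$ for $i\ne j$, with $0<\epsilon<1$. This matrix lies in $\mathcal U$, because the square root is increasing and strictly concave. As $\epsilon\to0$, it tends to the adjacency matrix of a path, whose second eigenvalue is simple with eigenvector $(\sin\frac{2\pi i}{n+1})_{i}$. Every nearby vector without zero entries has count two. So the count is two throughout $\mathcal G$.

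\emph{Step 3: the general case.} Let $x$ be a second eigenvector of $A\in\mathcal U$. For small $\epsilon>0$, the matrix $A+\epsilon xx^{\mathsf T}$ lies in $\mathcal U$, and its second eigenvalue is simple with eigenvector $x$. Approximating this matrix from $\mathcal G$, we see that $x$ is a limit of vectors with count two. Hence $x$ has at most two sign changes.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRS} A. Biswas, S. Roy and A. Sen, \emph{Strong comparison principle and symmetry results for the fractional $p$-Laplacian}, arXiv:2606.08559.
\bibitem{BL} L. Brasco and E. Lindgren, \emph{Higher Sobolev regularity for the fractional $p$-Laplace equation in the superquadratic case}, Adv. Math. 304 (2017), 300--354.
\bibitem{BMS} L. Brasco, S. Mosconi and M. Squassina, \emph{Optimal decay of extremals for the fractional Sobolev inequality}, Calc. Var. Partial Differential Equations 55 (2016), Art. 23.
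\bibitem{BSY} L. Brasco, M. Squassina and Y. Yang, \emph{Global compactness results for nonlocal problems}, Discrete Contin. Dyn. Syst. Ser. S 11 (2018), 391--424.
\bibitem{Br1} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. 172 (1995), 25--48.
\bibitem{Br2} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000), 157--204.
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.
\bibitem{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019), 889--977.
\bibitem{CL} W. Chen and C. Li, \emph{Maximum principles for the fractional $p$-Laplacian and symmetry of solutions}, Adv. Math. 335 (2018), 735--758.
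\bibitem{CLO} W. Chen, C. Li and B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006), 330--343.
\bibitem{Co} M. Cozzi, \emph{Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes}, J. Funct. Anal. 272 (2017), 4762--4837.
\bibitem{DMMS} L. Damascelli, S. Merch\'an, L. Montoro and B. Sciunzi, \emph{Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\R^N$}, Adv. Math. 265 (2014), 313--335.
\bibitem{DV} M. G. Delgadino and M. Vaughan, \emph{Continuous symmetrizations and uniqueness of solutions to nonlocal equations}, Anal. PDE 18 (2025).
\bibitem{DNP} L. De Luca, M. Novaga and M. Ponsiglione, \emph{The $0$-fractional perimeter between fractional perimeters and Riesz potentials}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 22 (2021), 1559--1596.
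\bibitem{DPV} E. Di Nezza, G. Palatucci and E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. 136 (2012), 521--573.
\bibitem{FW} M. M. Fall and T. Weth, \emph{Second radial eigenfunctions to a fractional Dirichlet problem and uniqueness for a semilinear equation}, preprint, 2024.
\bibitem{FZ} A. Figalli and Y. R.-Y. Zhang, \emph{Sharp gradient stability for the Sobolev inequality}, Duke Math. J. 171 (2022), 2407--2459.
\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013), 261--318.
\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.
\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.
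\bibitem{HLZ} H. Hajaiej, Q. Li and W. Zhan, \emph{Strict rearrangement inequalities for logarithmic $p$-Laplacians}, arXiv:2611.01366.
\bibitem{Ka} K. Kalmanson, \emph{Edgeconvex circuits and the traveling salesman problem}, Canad. J. Math. 27 (1975), 1000--1010.
\bibitem{Li} Y. Y. Li, \emph{Remark on some conformally invariant integral equations: the method of moving spheres}, J. Eur. Math. Soc. 6 (2004), 153--180.
\bibitem{O} A. Ortega, \emph{Boundary concentration and Pohozaev identity for the fractional $p$-Laplacian}, arXiv:2611.27394.
\bibitem{S} B. Sciunzi, \emph{Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$}, Adv. Math. 291 (2016), 12--23.
\bibitem{V} J. V\'etois, \emph{A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations}, J. Differential Equations 260 (2016), 149--161.
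\bibitem{XY} M. Xu and H. Yang, \emph{The direct moving plane method for weak solutions of the fractional $p$-Laplacian}, arXiv:2609.02225.
\bibitem{YZ} D. Ye and W. Zhang, \emph{Comparison principles for fractional $p$-Laplacian and applications}, arXiv:2609.02626.
\end{thebibliography}

\end{document}
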